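\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\newcommand{\Lie}[1]{\operatorname{\textsl{#1}}}
\newcommand{\GL}{\Lie{GL}}
\newcommand{\SL}{\Lie{SL}}
\newcommand{\SO}{\Lie{SO}}
\newcommand{\SP}{\Lie{Sp}}
\newcommand{\SU}{\Lie{SU}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
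\newcommand{\dF}{d_{\cF}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Compact hypercomplex manifolds of dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a compact simply connected hypercomplex eight-manifold
  either arises from four-dimensional geometry by the twist constructions
  of Joyce and Swann, or is an HKT manifold with holonomy in $\SL(2,\HH)$
  and $\hat A$-genus at least three. For arbitrary fundamental group, every
  compact example with Obata holonomy $\GL(2,\HH)$ is a deformation of one
  of Joyce's bundles over an anti-self-dual orbifold. No symmetry or
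  special metric is assumed. As an application, we find closed
  eight-manifolds that have almost hypercomplex structures but no
  integrable ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

A hypercomplex structure on a $4n$-manifold $M$ is a triple of complex
structures with $IJ=K=-JI$. It is preserved by exactly one torsion-free
connection $\nabla$, the Obata connection \cite{Obata}, whose holonomy lies
in $\GL(n,\HH)$. HyperK\"ahler manifolds are those with holonomy in
$\SP(n)$. Many of the others carry HKT metrics, the geometry of
supersymmetric sigma models with torsion \cite{GP}.

Mart\'\i n Cabrera \& Swann \cite{MS} expressed the intrinsic torsion of an
almost hyperHermitian structure through the exterior derivatives of its
K\"ahler forms. They deduced that the HKT equations force integrability,
and that twisting by a two-form in $S^2E$ does not change the obstruction
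to quaternionic integrability. Such twists go back to Joyce \cite{Joyce}
and were developed by Swann \cite{Swann}. They are the main source of
compact examples. This leaves two global questions. On which compact
manifolds can the obstruction be made to vanish? How many hypercomplex
manifolds are missed by twisting?

For $n=1$, Boyer \cite{Boyer} showed that the only compact examples are
tori, K3 surfaces and Hopf surfaces. For $n>1$, we know of no comparable
result that does not assume symmetry, flatness or a special metric. Nor do
we know of an earlier example of a closed almost hypercomplex manifold,
with $n>1$, that has been shown to have no hypercomplex structure.

Here we treat $n=2$. Our main result, Theorem~\ref{thm:main}, says that a
compact simply connected hypercomplex eight-manifold is one of the
following:
\begin{enumerate}
\item up to an arbitrarily small twist, one of Joyce's bundles of Hopf
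  surfaces over an anti-self-dual four-orbifold;
\item a twisted product of a K3 orbifold and a Hopf surface;
\item a twisted product of a K3 orbifold and a torus;
\item an HKT manifold with holonomy in $\SL(2,\HH)$, $h^{0,1}=0$ and
  $\hat A(M)\geqslant3$.
\end{enumerate}
In the first three cases the Euler and Pontryagin numbers vanish. So a
non-zero Euler characteristic forces both a trivial canonical bundle and an
HKT metric. In addition, $\hat A(M)$ is never negative, and never $1$
or~$2$. In \S\ref{sec:examples} this gives infinitely many closed almost
hypercomplex eight-manifolds with no hypercomplex structure, a quaternionic
counterpart of Van de Ven's theorem \cite{VdV} for complex surfaces.
Without any hypothesis on $\pi_1(M)$, we prove that holonomy $\GL(2,\HH)$
occurs only in case~(i), see Corollary~\ref{cor:holonomy}. The
hyperK\"ahler manifolds belong to case~(iv). We do not decide whether that
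case contains anything else.

The closest earlier work is due to Brienza, Fino, Grantcharov \& Verbitsky
\cite{BFGV}. They introduced the foliation given by the kernel of the Obata
Ricci tensor, and obtained Hopf fibrations on simply connected
non-hyperK\"ahler eight-manifolds that carry a \emph{strong} HKT metric.
There the metric supplies the symmetries. We start from the same foliation,
but have to produce the symmetries from compactness alone. Once they are
found, Joyce's bundles are recognised by a theorem of Pedersen, Poon \&
Swann \cite{PPS}. The HKT metric in case~(iv) comes from the criterion of
Grantcharov, Lejmi \& Verbitsky~\cite{GLV}.

The proof concerns an exact two-form $F$ in $S^2E$. In
\S\ref{sec:foliation} we show that its kernel is a totally geodesic
foliation whose derivative stays bounded near the zeros of~$F$. The form
$F^2$ is then an exact transverse measure. In \S\ref{sec:leaves} we
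integrate against it to show that the leaves are flat and that the
foliation is transversely conformal. The second fact comes from two
divergence identities for a quaternionic Riccati equation. In
\S\ref{sec:Euler} we deduce that either the foliation is parallel or there
is a vector field $e$ with $\nabla e=\id$. Parallel foliations are
described in \S\ref{sec:products}, and \S\ref{sec:classification} deals
with the manifolds that have no such form~$F$.

\section{Definitions and notation}
\label{sec:notation}

Throughout, $M$ is a compact connected hypercomplex eight-manifold, and $A$
ranges over $I,J,K$. Tangent spaces are left $\HH$-modules. We fix a
hyperHermitian metric~$g$, with K\"ahler forms $\omega_A=g(\cdot,A\cdot)$.
Boundedness refers to~$g$, and $C$ denotes a uniform constant.

A two-form $F$ \emph{lies in $S^2E$} if $F(A\cdot,A\cdot)=F$ for each~$A$.
On a quaternionic line all hyperHermitian metrics are proportional, and
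these forms are the anti-self-dual ones:
\begin{equation}
  \label{eq:asd}
  F\wedge F=-|F|^2\vol.
\end{equation}
The curvature $R$ of $\nabla$ is a two-form in $S^2E$ with values in the
$\HH$-linear endomorphisms \cite{Salamon}. Its real trace $\rho=\tr R$ is
the curvature of the trivial line bundle $\Lambda^8TM$, so it is exact. It
vanishes precisely when the restricted holonomy lies in $\SL(2,\HH)$.

\begin{definition}
  An \emph{exact instanton} is an exact two-form $F=d\theta$ that lies in
  $S^2E$ and is not identically zero.
\end{definition}

\begin{lemma}
  \label{lem:symmetric}
  A symmetric real-bilinear map $b$ between $\HH$-modules that is
  $\HH$-linear in one argument is zero. In particular, if $\cF\subset T_xM$
  is a quaternionic subspace with $R(\cF,\cF)=0$, then $R(X,Y)Y'=0$ for all
  $X\in T_xM$ and $Y,Y'\in\cF$.
\end{lemma}

\begin{proof}
  The vector $b(IY,JY')$ equals both $IJb(Y,Y')$ and $JIb(Y,Y')$. For the
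  second claim, the Bianchi identity makes $R(X,Y)Y'$ symmetric in $Y,Y'$.
\end{proof}

As $\nabla$ is torsion-free, each vector field $X$ satisfies
\begin{equation}
  \label{eq:Lie}
  L_XA=[A,\nabla X].
\end{equation}
Thus $X$ is tri-holomorphic exactly when $\nabla X$ is $\HH$-linear.

The manifold $M$ is a component of the real locus of the complex manifold
of twistor lines, cf.~\cite{HKLR}. This makes $I,J,K$ and $\nabla$ real
analytic. For an analytic connection the local and restricted holonomy
groups agree \cite[II.10]{KN}. Hence a parallel section or subbundle over a
small ball extends to the universal cover.

We now recall the two constructions. An \emph{Euler field} is a nowhere
zero vector field $e$ with $\nabla e=\id$. It has $\nabla(Ae)=A$, so
\begin{equation}
  \label{eq:Euler}
  [e,Ae]=0,\quad [Ie,Je]=-2Ke,\quad L_eA=0,\quad L_{Ie}J=-2K,
  \quad\text{etc.},
\end{equation}
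where `etc.' refers to cyclic permutations of $I,J,K$. These fields
generate a locally free action of $\RR\times\SP(1)$ whose orbits are
quaternionic submanifolds. The first factor is tri-holomorphic and the
second rotates the complex structures.

\begin{definition}
  A hypercomplex structure on $M$ is of \emph{Joyce type} if it has an
  Euler field with periodic flow.
\end{definition}

The orbit space is then a compact four-orbifold~$N$. Free actions of this
kind are classified in \cite{PPS}: the quotient is anti-self-dual and, up
to double covers, $M$ is the bundle of Hopf surfaces that Joyce
\cite{Joyce} associates to a circle bundle over $N$ with an anti-self-dual
connection. For a locally free action, this description applies in the
uniformising charts of~$N$. It explains the name, but is not used in our
proofs.

For the second construction, let $N$ be a \emph{K3 orbifold}, meaning a
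compact simply connected hyperK\"ahler four-orbifold. Let $L$ be a torus
$\HH/\ZZ^4$ with $G$ its group of translations, or a Hopf surface
$(\HH\setminus\{0\})/\Gamma$ with $G$ its group of hypercomplex
automorphisms. Here $\Gamma$ is a discrete cocompact group of right
multiplications, and $G$ is its normaliser modulo~$\Gamma$, which is
compact. A principal $G$-orbibundle $P\to N$ with connection gives an
almost hypercomplex structure on $P\times_GL$: use that of $N$ horizontally
and that of $L$ vertically.

\begin{definition}
  If $P\times_GL$ is a manifold and this structure is integrable, it is a
  \emph{twisted product} of $N$ and~$L$.
\end{definition}

These are the twists of $N\times L$ considered in \cite{Joyce,Swann}.

\section{The foliation of an exact instanton}
\label{sec:foliation}

Until the end of \S\ref{sec:products}, we fix an exact instanton
$F=d\theta$ and put $U=\{F\neq0\}$. When $F=\rho$, the next result gives
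the Ricci foliation of~\cite{BFGV}.

\begin{proposition}
  \label{prop:foliation}
  The form $F$ is analytic, so $U$ is dense. Over $U$, the kernel $\cF$ of
  $F$ is an integrable quaternionic line subbundle with totally geodesic
  leaves.
\end{proposition}

\begin{proof}
  The kernel of a form in $S^2E$ is quaternionic, so its rank is a multiple
  of four. If $\xi\wedge F=0$ with $\xi\neq0$, then $F$ has rank at most
  two, and so vanishes. Thus $d$ has injective symbol on $S^2E$, and
  elliptic regularity shows that $F$ is analytic.

  At each point $F$ corresponds to an element of $\mathfrak{sp}(2)$, so it
  is a sum $F_1+F_2$ of anti-self-dual forms on two orthogonal quaternionic
  lines. Then $F^4=6|F_1|^2|F_2|^2\vol$. Since $\int_MF^4=0$, the rank of
  $F$ is four throughout~$U$. The kernel is integrable because $dF=0$. The
  second fundamental form of a leaf is symmetric and $\HH$-linear, so it
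  vanishes by Lemma~\ref{lem:symmetric}.
\end{proof}

Let $\pi\colon TU\to Q=TU/\cF$ be the projection. Along the leaves,
$\nabla$ induces connections on $\cF$ and~$Q$. For a section $Y$ of $\cF$,
put
\begin{equation*}
  \tau_Y(\pi X)=\pi(\nabla_XY).
\end{equation*}
This defines a tensor $\tau\in\cF^*\otimes\End_\RR Q$ with
$\tau_{AY}=A\tau_Y$. A section $\nu$ of $Q$ is \emph{foliate}, i.e., it
descends to the local leaf spaces, precisely when
\begin{equation}
  \label{eq:foliate}
  \nabla_Y\nu=\tau_Y\nu\qquad\text{for all $Y\in\cF$}.
\end{equation}
As $F$ descends to the local leaf spaces, we also have
\begin{equation}
  \label{eq:nabla-F}
  \nabla_YF=-F(\tau_Y\cdot,\cdot)-F(\cdot,\tau_Y\cdot).
\end{equation}

\begin{proposition}
  \label{prop:bounded}
  The tensor $\tau$ is bounded on $U$.
\end{proposition}

\begin{proof}
  Choose $\delta>0$ so that the Obata geodesic $\gamma_Y(t)=\exp(tY)$
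  exists on $[0,1]$ whenever $|Y|\leqslant\delta$. Let $x\in U$,
  $Y\in\cF_x$ and $X\in\cF_x^\perp$, and identify $Q_x$ with $\cF_x^\perp$.
  Let $Z$ be the Jacobi field along $\gamma_Y$ with $Z(0)=X$ and
  $Z'(0)=\tau_YX$. It comes from a variation through geodesics that start
  tangent to~$\cF$. So, as long as $\gamma_Y$ stays in~$U$, it lies in a
  leaf and $\pi Z$ is foliate along it. For two such fields, $F(Z_1,Z_2)$
  is therefore constant, and we may choose the constant to be non-zero. By
  continuity $\gamma_Y$ never leaves~$U$. This is the usual completeness
  argument for nullity foliations, cf.~\cite{Ferus}.

  Now fix $X$ with $|X|=1$. Let $\phi(Y)\in Q_x$ be obtained from
  $\pi Z(1)$ by parallel transport back along~$\gamma_Y$. It is continuous
  in~$Y$, and by \eqref{eq:foliate} it has no zero in the ball
  $|Y|\leqslant\delta$ of~$\cF_x$.

  The map $Y\mapsto\tau_YX$ is $\HH$-linear between quaternionic lines, so
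  it multiplies all lengths by one factor~$m$. The Jacobi equation gives
  \begin{equation*}
    |\phi(Y)-X-\tau_YX|\leqslant C|Y|^2(1+m|Y|),
  \end{equation*}
  with $C$ independent of $x$ and~$X$. Suppose that $2/m\leqslant\delta$
  and $12C<m^2$. On the sphere $|Y|=2/m$ we then have
  $|\phi(Y)-\tau_YX|<2=|\tau_YX|$. So $\phi/|\phi|$ has degree one on this
  sphere, and $\phi$ has a zero inside it. This contradiction bounds~$m$.
\end{proof}

\section{Integration along the leaves}
\label{sec:leaves}

Write $\dF$ for the exterior derivative along the leaves. On $U$ the form
$F^2$ is a closed negative multiple of the volume form of~$Q$. So a
leafwise form $\beta$ determines a form $\beta\wedge F^2$ on~$U$, with
$d(\beta\wedge F^2)=\dF\beta\wedge F^2$.

\begin{lemma}
  \label{lem:Stokes}
  Let $h$ be a smooth positive function on an open set $U'\subset U$, such
  that $|\dF h|\leqslant Ch$ and the sets $\{h\geqslant\varepsilon\}$,
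  $\varepsilon>0$, are compact. Let $\beta$ be a leafwise three-form on
  $U'$ with $\beta\wedge F^2$ bounded. If $\dF\beta$ is everywhere
  non-negative, or everywhere non-positive, then $\dF\beta=0$.
\end{lemma}

\noindent
By \eqref{eq:nabla-F} and Proposition~\ref{prop:bounded}, we may take
$U'=U$ and $h=|F|$.

\begin{proof}
  Put $\chi_\varepsilon=\chi(h/\varepsilon)$, where $\chi$ is smooth,
  non-decreasing, zero on $[0,1]$ and one on $[2,\infty)$. Stokes' theorem
  gives
  \begin{equation*}
    \Bigl|\int\chi_\varepsilon\,\dF\beta\wedge F^2\Bigr|
    =\Bigl|\int\dF\chi_\varepsilon\wedge\beta\wedge F^2\Bigr|
    \leqslant C\vol\{0<h\leqslant2\varepsilon\}.
  \end{equation*}
  The right-hand side tends to zero with $\varepsilon$, and the first
  integrand has a fixed sign.
\end{proof}

\begin{proposition}
  \label{prop:flat}
  The bundles $\cF$ and $Q$ are flat along every leaf.
\end{proposition}

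\begin{proof}
  Their leafwise curvatures $R^\cF$ and $R^Q$ are induced by~$R$, so they
  are bounded and anti-self-dual. As $F$ is exact,
  $\int_M\rho^2\wedge F^2=0$. By \eqref{eq:asd}, the restriction
  $\tr R^\cF+\tr R^Q$ of $\rho$ to the leaves vanishes.

  Equation \eqref{eq:nabla-F} shows that $\tr\tau$ is a connection form for
  $\Lambda^4Q$, so $\tr R^Q=\dF\tr\tau$. Lemma~\ref{lem:Stokes}, with
  $\beta=\tr\tau\wedge\tr R^Q$, now gives $\tr R^Q=0$.

  Both curvatures thus take values in $\mathfrak{sp}(1)$, on which the
  trace form is definite. On a leaf, $\tr(R\wedge R)$ restricts to
  $\tr(R^\cF\wedge R^\cF)+\tr(R^Q\wedge R^Q)$, which is a fixed non-zero
  multiple of $(|R^\cF|^2+|R^Q|^2)\vol$. The result follows from
  $\int_M\tr(R\wedge R)\wedge F^2=0$.
\end{proof}

Put $\lambda=\frac14\tr\tau$. On a small piece of a leaf, choose parallel
$\HH$-linear identifications of $\cF$ and $Q$ with~$\HH$. The first comes
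from an affine coordinate on the leaf. Writing $u_0,\dots,u_3$ for
$1,i,j,k$, there are unique $\HH$-valued functions $c_0,\dots,c_3$ with
\begin{equation*}
  \tau_YX=\sum_{r=0}^3Yc_rXu_r,
\end{equation*}
and then $\lambda(Y)=\re(Yc_0)$.

\begin{proposition}
  \label{prop:tau}
  We have $c_1=c_2=c_3=0$. Moreover,
  \begin{equation}
    \label{eq:tau}
    \tau_YX=Yc_0X,\qquad \partial_Yc_0=-c_0Yc_0,\qquad
    \nabla_YF=-2\lambda(Y)F.
  \end{equation}
\end{proposition}

\begin{proof}
  For foliate $\nu$, the leafwise Hessian $\nabla^2_{Y',Y}\nu$ is symmetric
  by Proposition~\ref{prop:flat}, and $\HH$-linear in $Y$ by
  \eqref{eq:foliate}. So it vanishes, and we obtain the Riccati equation
  $(\nabla_{Y'}\tau)_Y=-\tau_Y\tau_{Y'}$. With $r,s,t$ now running from $1$
  to~$3$, this reads
  \begin{equation}
    \label{eq:Riccati}
    \begin{split}
      \partial_Yc_0&=-c_0Yc_0+\sum_rc_rYc_r,\\
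      \partial_Yc_t&=-c_0Yc_t-c_tYc_0+\sum_{r,s}\epsilon_{rst}\,c_rYc_s.
    \end{split}
  \end{equation}
  Put $a=|c_0|^2$, $b=\sum_r|c_r|^2$ and $z_r=\bar c_0c_r$. Let
  $V=\bar c_0$, the vector field dual to~$\lambda$. In the flat metric,
  $a=|\lambda|^2$ and $a+b=|\tau|^2/16$. The leaves have dimension four, so
  the three-forms $a\,{*\lambda}$ and $b\,{*\lambda}$ depend only on the
  conformal classes of $\cF$ and~$Q$. They are therefore defined on all
  of~$U$, and are bounded by Proposition~\ref{prop:bounded}. Their leafwise
  derivatives are $\dv(aV)\vol$ and $\dv(bV)\vol$.

  We use the identities $c+ici+jcj+kck=-2\bar c$ and
  $\re z^2=|z|^2-2|\im z|^2$. From \eqref{eq:Riccati} we get
  \begin{gather*}
    \dv V=2a-2b,\qquad
    \partial_Va=-2a^2+2ab-4\sum_r|\im z_r|^2,\\
    \partial_Vb=-4ab+2\sum_{r,s,t}\epsilon_{rst}\re(\bar c_tc_rz_s).
  \end{gather*}
  The first two equations give
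  \begin{equation*}
    \dv(aV)=-4\sum_r|\im z_r|^2.
  \end{equation*}
  By Lemma~\ref{lem:Stokes}, each $z_r$ is real. As $\re(\bar c_tc_r)$ is
  symmetric in $r$ and~$t$, the sum in $\partial_Vb$ then vanishes, and
  \begin{equation*}
    \dv(bV)=-2b(a+b).
  \end{equation*}
  A second use of Lemma~\ref{lem:Stokes} gives $b=0$. This proves the first
  two equations in~\eqref{eq:tau}. The third follows from
  \eqref{eq:nabla-F}, since $F(A\cdot,\cdot)+F(\cdot,A\cdot)=0$.
\end{proof}

One part of the leafwise curvature remains. With respect to
$TU=\cF\oplus\cF^\perp$, the connection along the leaves is triangular. Its
off-diagonal entry is a leafwise one-form $\eta$ with values in the flat
bundle $\Hom_\HH(Q,\cF)$. This is bounded, because
$g(\eta_YX,Y')=-(\nabla_Yg)(X,Y')$. The restriction of $R$ to the leaves is
the anti-self-dual form
\begin{equation}
  \label{eq:off-diagonal}
  \cR=\dF^\nabla\eta,\qquad\text{and}\qquad\dF^\nabla\cR=0.
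\end{equation}

\section{The Euler field}
\label{sec:Euler}

Let $U'\subset U$ be the set where $\lambda\neq0$. By \eqref{eq:tau}, the
map $Y\mapsto\tau_Y$ is injective there, and a unique section $e$ of $\cF$
has $\tau_e=\id_Q$. In the frames above, $e=c_0^{-1}$.

\begin{proposition}
  \label{prop:Euler}
  On $U'$ we have $\nabla e=\id$.
\end{proposition}

\begin{proof}
  For $w\in\Hom_\RR(Q,\cF)$ put
  \begin{equation*}
    \langle w,w\rangle=|\lambda|^2\,|F|^{-1}|w|^2.
  \end{equation*}
  This is unchanged if the metrics on $\cF$ and $Q$ are rescaled
  separately. In parallel frames, \eqref{eq:tau} shows that $|\lambda|^2$
  and $|F|$ both satisfy $\dF f=-2f\lambda$. So $\langle\cdot,\cdot\rangle$
  is parallel along the leaves. It is definite on~$U'$.

  The leafwise form $\beta=\langle\eta\wedge\cR\rangle$ on $U$ has
  $|\beta\wedge F^2|\leqslant C|F|$. By \eqref{eq:off-diagonal} and
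  \eqref{eq:asd}, we have
  $\dF\beta=\langle\cR\wedge\cR\rangle\leqslant0$. So
  Lemma~\ref{lem:Stokes} gives $\cR=0$ on~$U'$, and
  Lemma~\ref{lem:symmetric} gives $R(e,X)e=0$.

  Let $B=\nabla e-\id$. It takes values in $\cF$, because $\tau_e=\id_Q$.
  It vanishes on $\cF$, because $\partial_Yc_0^{-1}=Y$. Differentiating
  $Be=0$ gives $(\nabla_XB)e=-BX$, so
  \begin{equation*}
    0=R(e,X)e=(\nabla_eB)X-(\nabla_XB)e=(\nabla_eB)X+BX.
  \end{equation*}
  Hence $f=\langle B,B\rangle$ satisfies $e(f)=-2f$.

  Consider the leafwise volume form $m=|\lambda|^4\vol$. The form
  $e\hook m=a\,{*\lambda}$ is bounded and leafwise closed, as we saw in
  Proposition~\ref{prop:tau}. Therefore
  \begin{equation*}
    \dF\Bigl(\frac{e\hook m}{1+f}\Bigr)=\frac{2f}{(1+f)^2}\,m\geqslant0.
  \end{equation*}
  By \eqref{eq:tau} and Proposition~\ref{prop:bounded},
  Lemma~\ref{lem:Stokes} applies on $U'$ with $h=|F|\,|\lambda|$. It gives
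  $f=0$.
\end{proof}

\begin{theorem}
  \label{thm:dichotomy}
  Let $F$ be an exact instanton on a compact connected hypercomplex
  eight-manifold~$M$. Then $\cF$ extends to a quaternionic line subbundle
  of~$TM$, and either
  \begin{enumerate}
  \item $\cF=\HH e$ for an Euler field $e$ on $M$, or
  \item $\cF$ is parallel and its leaves are flat.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Suppose that $U'$ is not empty. The pair $(e,1)$ is parallel for the
  analytic connection $(X,t)\mapsto(\nabla X-t\id,dt)$ on $TM\oplus\RR$. So
  $e$ extends from a small ball to a field on the universal cover with
  $\nabla e=\id$. By analyticity, $e\hook F=0$. If $\gamma$ is a deck
  transformation, then $v=\gamma_*e-e$ is parallel and lies in $\ker F$.
  Thus $\tau_v=0$, so $v$ vanishes over $U'$ and hence everywhere.
  Therefore $e$ descends to~$M$. On $U$ we have $\tau_e=\id_Q$, so
  Proposition~\ref{prop:bounded} bounds $|e|$ from below. As $U$ is dense,
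  $e$ has no zeros.

  If $U'$ is empty, then $\tau=0$ and $\cF$ is parallel on~$U$. It extends
  from a small ball to a parallel subbundle over the universal cover. By
  analyticity the extension lies in $\ker F$, so it equals $\cF$ over~$U$.
  It thus descends to~$M$, and its leaves are flat by continuity.
\end{proof}

In case (i) the leaves need not be closed. As in Sasakian geometry, this
can be remedied by a small deformation. Here the deformation is a twist by
$F$ itself, in the sense of \cite[\S9]{MS}.

\begin{proposition}
  \label{prop:Joyce}
  In case \textup{(i)} of Theorem~\ref{thm:dichotomy}, the flow of $e$ is
  dense in a torus $T$ of automorphisms. There are arbitrarily small twists
  of $(I,J,K)$, on the same manifold, that are of Joyce type.
\end{proposition}

\begin{proof}
  Let $\mu=m\wedge F^2$, where $m(e,Ie,Je,Ke)=1$. The flow $\phi_t$ of $e$
  preserves $\nabla$, $F$ and~$\mu$. On $U$ write
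  $\nabla\mu=\alpha\otimes\mu$. From $L_e\mu=0$ we get $\alpha(e)=-8$, so
  the largest quaternionic subspace of $\ker\alpha$ is a complement
  to~$\cF$. Declare it orthogonal to $\cF$ and normalise by $|e|=|F|=1$.
  This gives a $\phi_t$-invariant hyperHermitian metric on~$U$.

  By Poincar\'e recurrence for the finite measure $|\mu|$, there are
  $x\in U$ and $t_l\to\infty$ with $\phi_{t_l}(x)\to x$. The images of a
  frame at $x$ then have a convergent subsequence. The affine
  transformations of $\nabla$ form a Lie group whose orbit maps into the
  frame bundle are closed embeddings \cite[I.3, II.1]{Kobayashi}. So
  $\phi_{t_l}$ has a convergent subsequence. A one-parameter subgroup with
  this property is dense in a torus.

  The group $T\times\SP(1)$ preserves $F$, so we may average $\theta$ over
  it. Since $\cF\hook F=0$, the functions $\theta(e)$ and $\theta(Ae)$ are
  then constant. Equation \eqref{eq:Euler} gives
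  $2\theta(Ke)=F(Ie,Je)=0$, etc.

  We claim that $\theta(e)\neq0$. Extend $m$ to a four-form on $M$ that
  annihilates an invariant complement to~$\cF$. By invariance, $dm$
  vanishes when four of its arguments lie in~$\cF$. If $\theta(e)=0$, then
  $\theta\wedge F$ annihilates~$\cF$, so $\theta\wedge F\wedge dm=0$. Then
  $\mu=d(\theta\wedge F\wedge m)$, contradicting $\int_M\mu\neq0$. We scale
  $F$ so that $\theta(e)=1$.

  For small $\xi$ in the Lie algebra of $T$, put
  \begin{equation*}
    \Phi X=X+\theta(X)\xi,\qquad A'=\Phi A\Phi^{-1}.
  \end{equation*}
  Vector fields $X,Z$ commuting with $\xi$ satisfy
  $[\Phi X,\Phi Z]=\Phi[X,Z]+F(X,Z)\xi$. As $F$ has type $(1,1)$ for~$A$,
  the Nijenhuis tensor of $A'$ vanishes on $\Phi X,\Phi Z$. Such fields
  span the tangent spaces where $\xi\neq0$, so by continuity $(I',J',K')$
  is hypercomplex. Let $\nabla'$ be its Obata connection.

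  The field $e'=\Phi e=e+\xi$ preserves each $A'$, and $A'e'=Ae$. As $\Phi$
  is $\SP(1)$-invariant, $L_{I'e'}J'=-2K'$. By \eqref{eq:Lie},
  $S=\nabla'e'$ commutes with each $A'$ and $[J',I'S]=-2K'$. Hence $S=\id$.
  It remains to choose $\xi$ so that $e+\xi$ generates a circle in~$T$.
\end{proof}

Taking $F=\rho$ gives the following result, with no restriction on the
fundamental group.

\begin{corollary}
  \label{cor:holonomy}
  Let $M$ be a compact hypercomplex eight-manifold whose holonomy is
  irreducible and whose restricted holonomy does not lie in $\SL(2,\HH)$;
  for instance, let the holonomy be $\GL(2,\HH)$. Then $M$ has an Euler
  field, and an arbitrarily small twist makes it of Joyce type.\qed
\end{corollary}

The Euler field is the tool with which Soldatenkov \cite{Soldatenkov}
proved that $\SU(3)$ has holonomy $\GL(2,\HH)$. The corollary shows that
every compact example has one.

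\section{Twisted products}
\label{sec:products}

We turn to case (ii) of Theorem~\ref{thm:dichotomy}. We need the following
facts about a Riemannian foliation of a compact simply connected manifold.
\begin{enumerate}
\item It is taut \cite{Ghys}. Equivalently \cite{Rummler}, there is a form
  $\chi$ that restricts to a volume form on the leaves and has
  $d\chi(X,\cdot)|_{\cF}=0$ for all~$X$.
\item The directions normal to a leaf inside its closure are spanned by
  globally defined transverse Killing fields \cite[Chapter~5]{Molino}.
\item If the leaves are closed, the leaf space is an orbifold. Each leaf
  then has a neighbourhood $(L\times D)/\Delta$, where $L$ is its holonomy
  cover, $D$ is a ball and $\Delta$ is finite \cite[Chapter~3]{Molino}.
\end{enumerate}

\begin{proposition}
  \label{prop:K3}
  Suppose that $M$ is simply connected and $\cF$ is parallel. Then the
  leaves are closed, and the projection to the leaf space is a
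  tri-holomorphic map onto a K3 orbifold~$N$.
\end{proposition}

\begin{proof}
  The connection on $Q$ is now defined in all directions. For $Y\in\cF$,
  the Bianchi identity makes $\pi R(Y,X)X'$ symmetric in $X,X'$, so it
  vanishes. Together with \eqref{eq:foliate}, this shows that $I,J,K$ and
  $\nabla$ descend to the local leaf spaces, as does~$F$.

  Since $F$ is analytic and $M$ is compact, its order of vanishing is
  bounded by some integer~$l_0$. Put $p=(l_0+2)!$. For a hyperHermitian
  metric $\gamma$ on a local leaf space, the metric
  \begin{equation*}
    g_Q=\Bigl(\sum_{l=0}^{l_0}|\nabla^lF|_\gamma^{2p/(l+2)}\Bigr)^{1/p}
    \gamma
  \end{equation*}
  is smooth and independent of~$\gamma$. So the foliation is Riemannian.

  Suppose that $\beta$ is a basic one-form with $d\beta\in S^2E$. By
  tautness, $\int_Md\beta\wedge d\beta\wedge\chi=0$, so $d\beta=0$ by
  \eqref{eq:asd}. As $M$ is simply connected,
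  \begin{equation}
    \label{eq:basic}
    \text{$\beta$ basic and $d\beta\in S^2E$}\quad\Longrightarrow\quad
    \text{$\beta=df$ with $f$ basic}.
  \end{equation}
  This applies to the form defined by $\nabla g_Q=\beta\otimes g_Q$. After
  rescaling, $g_Q$ is therefore hyperK\"ahler, and in particular
  Ricci-flat.

  For a transverse Killing field $\zeta$, Bochner's formula on the local
  leaf spaces reads $\tr\nabla^2|\zeta|^2=2|\nabla\zeta|^2$. The strong
  maximum principle shows that $\zeta$ is parallel. Its dual one-form is
  closed, hence exact, so it has a zero. Thus $\zeta=0$ and the leaves are
  closed. The leaf space is simply connected because $M$ is.
\end{proof}

\begin{theorem}
  \label{thm:products}
  Under the hypotheses of Proposition~\ref{prop:K3}, $M$ is a twisted
  product of $N$ with a Hopf surface or a torus.
\end{theorem}

\begin{proof}
  The holonomy cover $L$ of a leaf is a compact manifold with an atlas whose
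  transition maps are similarities $q\mapsto qc+v$. By Fried \cite{Fried},
  it is a quotient of $\HH$ or of $\HH\setminus\{0\}$. A map
  $q\mapsto qc+v$ with $c\neq1$ has a fixed point, so $L$ is a torus or a
  Hopf surface. All the covers $L$ are diffeomorphic, so only one type
  occurs. By \eqref{eq:foliate}, $Q$ has a parallel frame over each~$L$.

  \emph{Hopf surfaces.} Lift $\cR$ to $\HH\setminus\{0\}$ and use parallel
  frames. It is closed and anti-self-dual, so its components are harmonic
  functions. It has two arguments in $\cF$ and takes its values in $\cF$,
  so $|q|\,|\cR|$ is invariant under $\Gamma=\pi_1(L)$, hence bounded. A
  harmonic function on $\RR^4\setminus\{0\}$ that is bounded by $C/|q|$ is
  zero. So $TM$ is flat along the leaves.

  The fundamental group of a leaf has a normal subgroup of finite index
  generated by an element $\gamma\in\Gamma$ with $|\gamma|\neq1$. Parallel
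  transport $\Pi_\gamma$ around $\gamma$ acts trivially on $Q$ and scales
  lengths in~$\cF$ by a factor different from one. Hence
  $\cH=\ker(\Pi_\gamma-\id)$ is a quaternionic complement to~$\cF$. It
  consists of the vectors with finite orbit under leafwise parallel
  transport. So it is globally defined and parallel along the leaves, and
  it is smooth because $\Pi_\gamma-\id$ has constant rank.

  If $X$ is a section of $\cH$ with $\pi X$ foliate, then $\nabla_YX=0$ for
  each section $Y$ of~$\cF$. Thus $[X,Y]=\nabla_XY$, which is $\HH$-linear
  in~$Y$. Horizontal transport for $\cH$ therefore identifies the fibres as
  hypercomplex manifolds. So $\cH$ comes from a connection on the principal
  orbibundle $P$ of isomorphisms from a fixed $L$ to the fibres, and
  $M=P\times_GL$.

  \emph{Tori.} Here $\Hom_\HH(Q,\cF)$ has a parallel frame over~$L$. By
  \eqref{eq:off-diagonal}, the components of $\cR$ are exact anti-self-dual
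  forms on~$L$, so $\cR=0$. The period lattices of the tori $L$ form a
  local system inside~$\cF$, which is trivial as $M$ is simply connected. A
  basis gives vector fields $\xi_1,\dots,\xi_4$, parallel along the leaves,
  which generate a $T^4$-action.

  Let $\xi$ be one of them, with flow $\phi_t$. The Jacobi field
  $Z(t)=d\phi_t(X)$ has $Z''=R(\xi,Z)\xi=0$, by Lemma~\ref{lem:symmetric}.
  Since $\phi_1=\id$, we get $X=\Pi(X+\nabla_X\xi)$, where $\Pi$ is
  parallel transport around the orbit. So $\nabla\xi=\Pi^{-1}-\id$ is
  $\HH$-linear, and the action is tri-holomorphic.

  The connection form of $\Lambda^4\cF$ in the frame
  $\xi_1\wedge\dots\wedge\xi_4$ is now basic. By \eqref{eq:basic} it is
  exact, so $\cF$ has a parallel metric. As $\nabla\xi$ is $\HH$-linear,
  \begin{equation*}
    \nabla^2_{X,X}\xi+\nabla^2_{IX,IX}\xi=IR(IX,X)\xi.
  \end{equation*}
  The right-hand side changes sign when $X$ is replaced by $JX$. Hence
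  $\tr_g\nabla^2\xi=0$ and, for the parallel metric on $\cF$, we have
  $\tr_g\nabla^2|\xi|^2=2|\nabla\xi|^2$. The maximum principle gives
  $\nabla\xi=0$. So $I,J,K$ have constant matrices in the frame
  $\xi_1,\dots,\xi_4$. The orthogonal complement of $\cF$ for a
  $T^4$-invariant hyperHermitian metric is then a principal connection that
  exhibits $M$ as a twisted product.
\end{proof}

\begin{remark}
  \label{rem:curvature}
  Write the self-dual part of the curvature of a twisted product as
  $\sum_A\omega_A\otimes v_A$, with $\omega_A$ the K\"ahler forms of $N$
  and $v_A$ vertical. Integrability is equivalent to $v_K=Iv_J$, etc., that
  is, to $v_A=Av$ for one field~$v$. Each $v_A$ is tri-holomorphic on the
  fibres, so by \eqref{eq:Lie} the field $v$ is parallel on them. For Hopf
  surfaces this forces $v=0$, and the connection is anti-self-dual. For
  tori, $v\neq0$ is allowed; such twists were used by Swann \cite{Swann} to
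  obtain manifolds without HKT metrics.
\end{remark}

\section{Classification}
\label{sec:classification}

It remains to consider manifolds without exact instantons. Grantcharov,
Lejmi \& Verbitsky \cite{GLV} proved that a compact eight-manifold with
Obata holonomy in $\SL(2,\HH)$ admits an HKT metric if and only if
$h^{0,1}$ is even. We verify this condition by a Hodge index argument of
the kind used there.

\begin{proposition}
  \label{prop:regular}
  If $M$ is simply connected and has no exact instanton, then its holonomy
  lies in $\SL(2,\HH)$, $h^{0,1}(M,I)=0$, it admits an HKT metric, and
  $\hat A(M)\geqslant3$.
\end{proposition}

\begin{proof}
  We have $\rho=0$, so the holonomy lies in $\SL(2,\HH)$. Rescale $g$ so
  that its volume form is parallel. Then $\Theta=(\omega_J+i\omega_K)^2$
  and its cyclic permutations are parallel. So $\Theta$ is a holomorphic
  volume form for~$I$, and $\Psi=\omega_J^2+\omega_K^2-2\omega_I^2$ is
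  closed.

  Let $\gamma$ be a $\bar\partial$-closed $(0,1)$-form. For $t\in\mathbb C$
  and a real function $f$, put
  $\theta=t\gamma+\overline{t\gamma}+d^cf$. Then $d\theta$ is a real
  $(1,1)$-form. The operator $f\mapsto g(dd^cf,\omega_I)$ has index zero
  and its kernel is the constants, so its cokernel has real dimension one.
  We may therefore choose $t\neq0$ and $f$ so that $d\theta$ is orthogonal
  to $\omega_I$ everywhere.

  Write $d\theta=\sigma_0+\sigma_1$, with $\sigma_0\in S^2E$ and
  $\sigma_1(J\cdot,J\cdot)=-\sigma_1$. Under the action of the unit
  quaternions on forms, $\sigma_0$ is invariant, $\sigma_1$ has spin one
  and $\Psi$ has spin two. So $(d\theta)^2\wedge\Psi=\sigma_1^2\wedge\Psi$.
  The form $\sigma_1$ corresponds to a trace-free quaternionic Hermitian
  matrix. Diagonalising it, we get
  $\sigma_1=s(\omega_I'-\omega_I'')$, where
  $\omega_A=\omega_A'+\omega_A''$ is the splitting along two orthogonal
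  quaternionic lines. Then
  \begin{equation*}
    \Psi=2(\omega_J'\wedge\omega_J''+\omega_K'\wedge\omega_K''
    -2\omega_I'\wedge\omega_I''),\qquad
    \sigma_1^2\wedge\Psi=32s^2\vol.
  \end{equation*}
  Stokes' theorem gives $s=0$. So $d\theta$ lies in $S^2E$, and is zero by
  hypothesis. Thus $\theta$ is exact and $\gamma$ is $\bar\partial$-exact.
  This proves $h^{0,1}=0$, and \cite{GLV} gives an HKT metric.

  The $(2,0)$-form $\Omega$ of that metric has $\partial\Omega=0$
  \cite{GP}, and $\Omega^2$ is a positive multiple of~$\Theta$. So
  $\int_M\bar\Omega^2\wedge\Theta\neq0$ and $h^{0,2}\geqslant1$. As the
  canonical bundle is trivial, Riemann--Roch and Serre duality give
  \begin{equation*}
    \hat A(M)=\chi(M,\mathcal O)=2-2h^{0,1}+h^{0,2}\geqslant3.\qedhere
  \end{equation*}
\end{proof}

\begin{theorem}
  \label{thm:main}
  Let $M$ be a compact simply connected hypercomplex eight-manifold. Then
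  one of the following holds:
  \begin{enumerate}
  \item $M$ has an Euler field whose flow is dense in a torus of
    automorphisms, and an arbitrarily small twist makes $M$ of Joyce type;
  \item $M$ is a twisted product of a K3 orbifold and a Hopf surface;
  \item $M$ is a twisted product of a K3 orbifold and a torus;
  \item $M$ has holonomy in $\SL(2,\HH)$, $h^{0,1}=0$ and
    $\hat A(M)\geqslant3$, and it admits an HKT metric.
  \end{enumerate}
  In cases \textup{(i)--(iii)}, the Euler characteristic and all Pontryagin
  numbers of $M$ vanish.
\end{theorem}

\begin{proof}
  If there is no exact instanton, Proposition~\ref{prop:regular}
  gives~(iv). Otherwise, Theorem~\ref{thm:dichotomy},
  Proposition~\ref{prop:Joyce} and Theorem~\ref{thm:products} give one of
  (i)--(iii). In each of these cases, some torus action has a nowhere zero
  generating field. It is, respectively, the Euler field, the radial field
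  of the fibres, which is central in~$G$, and a translation of the fibres.
  Such a field is Killing for a suitable metric, so the characteristic
  numbers vanish~\cite{Bott}.
\end{proof}

\begin{corollary}
  \label{cor:geography}
  Let $M$ be a compact simply connected hypercomplex eight-manifold.
  \begin{enumerate}
  \item Either $\hat A(M)\geqslant3$, or the $\hat A$-genus, signature and
    Euler characteristic of $M$ all vanish.
  \item If one of these three numbers is non-zero, then $M$ has
    holomorphically trivial canonical bundle and admits an HKT metric.
  \item If $M$ has holonomy in $\SL(2,\HH)$ and no HKT metric, then it is a
    twisted product of a K3 orbifold and a torus.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Only the last part needs comment. An Euler field has divergence $8$ with
  respect to a parallel volume form, which is impossible on a compact
  manifold. In the Hopf case of Theorem~\ref{thm:products}, the element
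  $\Pi_\gamma$ of the holonomy group has determinant different from one.
\end{proof}

\section{Examples}
\label{sec:examples}

All four cases of Theorem~\ref{thm:main} occur, as recorded in
Table~\ref{tab:types}. We finish with manifolds that fall outside the list.

\begin{table}[ht]
  \centering
  \begin{tabular}{clc}
    \toprule
    Case & Example & $\hat A$\\
    \midrule
    (i) & $\SU(3)$, fibred over $\mathbb{CP}^2$ \cite{Joyce} & $0$\\
    (ii) & $(S^1\times S^3)$-bundles over K3 surfaces \cite{Joyce} & $0$\\
    (iii) & $T^4$-bundles over K3 surfaces \cite{Swann} & $0$\\
    (iv) & irreducible hyperK\"ahler manifolds; $K3\times K3$ & $3$; $4$\\
    \bottomrule
  \end{tabular}
  \medskip
  \caption{Simply connected hypercomplex eight-manifolds.}
  \label{tab:types}
\end{table}

\subsection{Other special holonomies}

A compact eight-manifold with Riemannian holonomy $\Lie{Spin}(7)$ or
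$\SU(4)$ is simply connected and has $\hat A=1$ or $2$, respectively
\cite{Joyce-book}. By Corollary~\ref{cor:geography}, the underlying smooth
manifold has no hypercomplex structure, with either orientation.

\subsection{Almost hypercomplex manifolds with no integrable structure}

The boundary connected sum of $28$ copies of the eight-dimensional
$E_8$-plumbing is bounded by the standard sphere \cite{KM}. Attaching a
disc gives a closed three-connected manifold~$W$, parallelisable away from
a point, whose signature and fourth Betti number are both~$224$. For
$k\geqslant1$, put
\begin{equation*}
  M_k=kW\mathbin{\#}(248k-1)(S^4\times S^4).
\end{equation*}

\begin{theorem}
  Each $M_k$ admits an almost hypercomplex structure, but no hypercomplex
  structure.
\end{theorem}

\begin{proof}
  The Euler characteristic is $\chi=2+224k+2(248k-1)=720k$. We have
  $p_1=0$, so the signature theorem gives $p_2=1440k$. Hence
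  $\hat A(M_k)=-p_2/1440=-k$.

  As $M_k$ is parallelisable away from a point, $TM_k$ is the pull-back of
  a bundle over $S^8$ by a map of degree one. Since
  $\pi_7(\SO(8))=\ZZ^2$, that bundle is determined by its Euler number
  $720k$ and its Pontryagin number $1440k$. A generator of
  $\pi_7(\SP(2))=\ZZ$ gives a bundle with Euler number $c_4=12$ and
  $p_2=2c_4=24$. So our bundle is $60k$ times this one, and $M_k$ has an
  $\SP(2)$-structure.

  Any almost complex structure on $M_k$ has $c_1=c_3=0$ for reasons of
  degree, and $2c_2=-p_1=0$. So $p_2=2\chi>0$ in the orientation that it
  induces, which is therefore the given one. A hypercomplex structure would
  thus have $\hat A=-k$, contradicting Corollary~\ref{cor:geography}.
\end{proof}

In particular, no almost hyperHermitian structure on $M_k$ solves the
equations $Id\omega_I=Jd\omega_J=Kd\omega_K$ of~\cite{MS}.

\end{document}
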